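\documentclass[12pt]{article}
\usepackage{amssymb,amsmath,amsthm}

\newcommand{\RCA}{\mathrm{RCA}}
\newcommand{\WKL}{\mathrm{WKL}}
\newcommand{\RT}{\mathrm{RT}}
\newcommand{\TT}{\mathrm{TT}}
\newcommand{\BS}{\mathrm{B}\Sigma}
\newcommand{\IS}{\mathrm{I}\Sigma}
\newcommand{\CS}{\mathrm{C}\Sigma}
\newcommand{\W}{\mathcal{W}}
\newcommand{\U}{\mathcal{U}}
\newcommand{\NN}{\mathcal{N}}
\newcommand{\D}{\mathcal{D}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\N}{\mathbb{N}}
\newcommand{\eps}{\varepsilon}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}

\title{Homogeneous self-embeddings and the first order part of Ramsey's Theorem for pairs}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We prove that Ramsey's Theorem for pairs and two colors is $\Pi^1_1$ conservative over $\RCA_0+\BS^0_2$, so its first order part is exactly $\BS_2$. Conservation still holds when we add Weak K\"onig's Lemma and the statement that every finite coloring of the nodes of the binary tree is constant on the range of a self-embedding. It fails for colorings of pairs of nodes. With two colors, that statement already has a first order consequence which does not follow from $\Sigma_2$ induction.
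\end{abstract}

\section{Introduction}

This article concerns homogeneous sets and homogeneous self-embeddings of the full binary tree, and the facts about numbers that can be proved from their existence. Our embeddings respect the tree order but need not respect meets or levels.

\begin{defn}
A \textbf{self-embedding} of $2^{<\N}$ is a map $h:2^{<\N}\to 2^{<\N}$ such that $\sigma\subseteq\tau$ exactly when $h(\sigma)\subseteq h(\tau)$. We consider three principles.
\begin{itemize}
\item $\RT^2_2$: for every coloring of the pairs of numbers with two colors, there is an infinite set whose pairs all have one color.
\item $\TT^1$: for every $k$, every coloring of $2^{<\N}$ with $k$ colors is constant on the range of some self-embedding.
\item $\TT^2_2$: for every coloring of the pairs $\sigma\subsetneq\tau$ in $2^{<\N}$ with two colors, there is a self-embedding such that all comparable pairs in its range have one color.
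\end{itemize}
Such sets and self-embeddings are called \textbf{homogeneous}.
\end{defn}

Binns, Kjos-Hanssen, Lerman, Schmerl and Solomon \cite{bklss} measured the difficulty of finding self-embeddings of computable trees. Their hardest case is handled by finding a copy of $2^{<\N}$ inside the tree. They also showed that $\WKL_0$ does not prove the Chain/Antichain Principle for trees, which is a consequence of $\RT^2_2$. The tree theorems of Chubb, Hirst and McNicholl \cite{chm} bring these two subjects together: $\TT^2_2$ asks for a copy of $2^{<\N}$, and it implies both $\RT^2_2$ and $\TT^1$. Our aim is to study the \textbf{first order parts} of these principles, that is, the sentences of first order arithmetic which they prove over $\RCA_0$.

For $\RT^2_2$ this problem has a long history. Hirst \cite{hirst} showed that $\RT^2_2$ implies the bounding scheme $\BS^0_2$. Cholak, Jockusch and Slaman \cite{cjs} showed that it is $\Pi^1_1$ conservative over $\RCA_0$ with the stronger induction scheme $\IS^0_2$. These results left open whether $\RT^2_2$ is $\Pi^1_1$ conservative over $\RCA_0+\BS^0_2$. Chong, Slaman and Yang proved this for the Chain/Antichain Principle \cite{csy12} and showed that $\RT^2_2$ does not imply $\IS^0_2$ \cite{csy17}. Patey and Yokoyama \cite{py} proved conservation for $\forall\Pi^0_3$ sentences, and Fiori-Carones, Ko{\l}odziejczyk, Wong and Yokoyama \cite{fkwy} reduced the full question to $\forall\Pi^0_5$ sentences. The strongest earlier results known to us are due to Le Hou\'erou, Levy Patey and Yokoyama. They proved conservation for $\forall\Pi^0_4$ sentences \cite{lpy4}, and $\Pi^1_1$ conservation when the well-foundedness of $\eps_0$ is added to the base theory \cite{lpywf}.

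The same question arises for $\TT^1$, which follows from $\IS^0_2$ and implies $\BS^0_2$ \cite{chm}. Corduan, Groszek and Mileti \cite{cgm} showed that it does not follow from $\BS^0_2$. Chong, Li, Wang and Yang \cite{clwy} proved that it is $\Pi^1_1$ conservative over $\BS^0_2$ together with the additional scheme $\mathrm{P}\Sigma^0_1$, and Chong, Wang and Yang \cite{cwy} proved that it is $\Pi^0_3$ conservative over $\RCA_0$. The principle $\TT^2_2$ lies strictly between $\RT^2_2$ and $\mathrm{ACA}_0$, by $\omega$-model constructions of Patey \cite{patey} and of Dzhafarov and Patey \cite{dp}.

We answer both conservation questions. In Section \ref{sec:frame}, we give a method for adding a set to a countable model without losing $\BS^0_2$. In Section \ref{sec:rt}, we use it to add homogeneous sets for $\RT^2_2$, and in Section \ref{sec:tt1}, we use it to add homogeneous self-embeddings for $\TT^1$. The outcome is our main result, Theorem \ref{thm:main}:
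\begin{center}
\emph{$\WKL_0+\RT^2_2+\TT^1$ is $\Pi^1_1$ conservative over $\RCA_0+\BS^0_2$.}
\end{center}
In Section \ref{sec:tt2}, we show that $\TT^2_2$ proves the cardinality scheme for $\Sigma^0_3$ formulas. Hence it is not conservative even over $\IS^0_2$, and its first order part is strictly larger than that of $\RT^2_2$. We do not determine that first order part, and we leave open whether $\TT^2_2$ implies $\IS^0_2$.

Much of our method comes from earlier work. We use the control of the first jump from \cite{cjs}, with requirements handled in blocks as in \cite{csy12,lpywf}. The idea of applying Weak K\"onig's Lemma to the $\Delta^0_2$ sets of a model of $\BS^0_2$ comes from Belanger \cite{bel} and from \cite{fkwy}. The new step is in Lemmas \ref{lem:rt} and \ref{lem:tt}, which meet a whole block of requirements without any well-foundedness assumption. Their proofs thin a sequence of finite sets in the manner of the grouping principle of \cite{py}.

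We follow Simpson \cite{simpson} for subsystems of second order arithmetic and Kaye \cite{kaye} for fragments of first order arithmetic. The scheme $\BS^0_n$ consists of the statements
\[
\forall x<a\,\exists y\,\varphi\ \rightarrow\ \exists b\,\forall x<a\,\exists y<b\,\varphi
\]
for $\Sigma^0_n$ formulas $\varphi$. Its first order version $\BS_n$ includes bounded induction. Recall that $\BS_2$ is equivalent to bounding for $\Pi_1$ formulas, and that it implies $\IS_1$ and induction for $\Delta_2$ definable sets. We write $\lambda$ for the empty string, and $F<Y$ when every element of $F$ is less than every element of $Y$.

\section{Preserving $\Sigma^0_2$ bounding}
\label{sec:frame}

Throughout Sections \ref{sec:frame}--\ref{sec:tt1}, $M$ is a countable model of $\BS_2$. Numbers are elements of $M$, and \textbf{finite} means coded in $M$. A set $Z\subseteq M$ \textbf{preserves} $\BS_2$ if $(M,Z)$ satisfies $\IS_1$ and $\BS_2$ in the language with a predicate for $Z$. In this case the $\Delta_1(Z)$ definable sets form a model $M[Z]$ of $\RCA_0+\BS^0_2$. Definitions may always use parameters from $M$.

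Given such a $Z$, we want to build sets $G$ for which $Z\oplus G$ preserves $\BS_2$. We do so by placing the jump of $Z\oplus G$ in a model of $\RCA_0^*$. This theory is obtained from $\RCA_0$ by replacing $\Sigma^0_1$ induction with bounded induction and the totality of exponentiation. It proves $\BS^0_1$ \cite{ss}, and adding Weak K\"onig's Lemma to it gives $\WKL_0^*$. We need three known results.

\begin{thm}
\label{thm:known}
Let $(M,\mathcal S)$ be countable.
\begin{enumerate}
\item (H\'ajek \cite{hajek}) If $(M,\mathcal S)\models\RCA_0+\BS^0_2$, then there is $\mathcal S'\supseteq\mathcal S$ with $(M,\mathcal S')\models\WKL_0+\BS^0_2$.
\item (See \cite[Section VIII.2]{simpson}.) If $(M,\mathcal S)\models\WKL_0$ and $Z\in\mathcal S$, then there is $W\in\mathcal S$ whose columns $W_e=\{x\mid\langle e,x\rangle\in W\}$, for $e\in M$, include $Z$ and form a model of $\WKL_0$ over $M$.
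\item (Simpson and Smith \cite{ss}) If $(M,\mathcal S)\models\RCA_0^*$, then there is $\mathcal S'\supseteq\mathcal S$ with $(M,\mathcal S')\models\WKL_0^*$.
\end{enumerate}
\end{thm}

Fix a set $Z$ which preserves $\BS_2$. By parts 1 and 2, there is a set $W$ which preserves $\BS_2$ such that $\W=\{W_e\mid e\in M\}$ contains $Z$ and $(M,\W)\models\WKL_0$.

Let $\D$ be the family of $\Delta_2(W)$ definable sets. By $\BS_2(W)$, these sets are closed under bounded quantification and satisfy induction, and every $\Sigma^0_1$ formula with parameters in $\D$ is equivalent to a $\Sigma_2(W)$ formula. Hence $(M,\D)\models\RCA_0^*$. By part 3, fix $\NN\supseteq\D$ with $(M,\NN)\models\WKL_0^*$.

The two models have different uses. In $\W$ we can iterate a function any finite number of times, and we do all of our combinatorics there. In $\NN$ we may be unable to iterate, but every $\Sigma_1(W)$ or $\Pi_1(W)$ relation is a set. We first use $\NN$ to obtain an ultrafilter on $\W$.

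\begin{lem}
\label{lem:U}
There is a family $\U\subseteq\W$ with the following properties.
\begin{enumerate}
\item $\{e\mid W_e\in\U\}\in\NN$.
\item $M\in\U$, and every member of $\U$ is unbounded.
\item If $X\in\U$, $x,k\in M$ and $g:X\setminus[0,x]\to k$ is in $\W$, then some color class of $g$ is in $\U$.
\end{enumerate}
\end{lem}

\begin{proof}
Let $T$ be the set of binary strings $\rho$ for which there is $y>|\rho|$ with
\[
\forall e<|\rho|\ (\rho(e)=1\leftrightarrow y\in W_e).
\]
This is a $\Sigma_1(W)$ tree with strings of every length, so it has a path $P\in\NN$. For each $n$, fix $y_n>n$ witnessing that $P\restriction n\in T$. Taking $n$ above two given indices shows that $P(e)$ depends only on the set $W_e$. Thus $\U=\{W_e\mid P(e)=1\}$ has Property 1. Property 2 holds because $W_e\in\U$ if and only if $y_n\in W_e$, for any $n>e$.

For Property 3, each color class is in $\W$, and the statement $W_e=g^{-1}(j)$ is $\Pi_1(W)$. By $\BS_2(W)$, there is $n>x$ such that $X$ and all the color classes have indices below $n$. Then $y_n\in X\setminus[0,x]$, and the class containing $y_n$ is in $\U$.
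\end{proof}

The next lemma is the compactness argument shared by our two applications.

\begin{lem}
\label{lem:blocks}
Let $X\in\U$. Let ``$A$ is $x$-small'' be a relation in $\W$ between numbers $x$ and finite sets $A\subseteq X\setminus[0,x]$. Assume that the empty set is always $x$-small and that subsets of $x$-small sets are $x$-small. Then at least one of the following holds.
\begin{enumerate}
\item[(a)] For some $x$ there is $X'\in\U$ with $X'\subseteq X\setminus[0,x]$ such that every finite subset of $X'$ is $x$-small.
\item[(b)] For all $x_0,N\in M$ and every function $k\in\W$ with positive values, there is a finite sequence $x_0<x_1<\dots<x_N$ with this property: for $i<N$, every finite coloring of $X_i=X\cap(x_i,x_{i+1}]$ with at most $k(x_i)$ colors has a class which is not $x_i$-small.
\end{enumerate}
\end{lem}

\begin{proof}
Assume that (a) fails. For $x\in M$ and $l>0$, consider the tree of colorings $X\cap(x,y]\to l$, as $y$ varies, in which all classes are $x$-small. If it has a node for every $y$, then it has a path in $\W$. By Lemma \ref{lem:U}, one class of this path is in $\U$, giving (a).

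So for all $x$ and $l>0$ there is a least $y=h(x,l)>x$ for which no such coloring exists. The function $h$ is found by a search and therefore belongs to $\W$. Define $x_{i+1}=h(x_i,k(x_i))$ by primitive recursion in $\W$.
\end{proof}

We now describe how the jump is controlled. Let $\Phi_e^A$ be the computation of the $e$th program with oracle $A$ and no input. By convention, a computation which halts in fewer than $s$ steps asks only about numbers below $s$. For a finite set $F$, let
\[
J(F)=\{e\mid\Phi_e^{Z\oplus F}\text{ halts in fewer than }\max F\text{ steps}\},
\]
with $J(\emptyset)=\emptyset$. The relation $e\in J(F)$ belongs to $\W$, and $J(F)\subseteq J(F\cup E)$ whenever $F<E$.

\begin{defn}
A \textbf{condition} is a triple $(F_0,F_1,Y)$ in which $F_0$ and $F_1$ are finite, $Y\in\W$ is unbounded and $F_0\cup F_1<Y$. It is coded using an index for $Y$. A condition $(F_0',F_1',Y')$ \textbf{extends} $(F_0,F_1,Y)$ if $Y'\subseteq Y$ and $F_c\subseteq F_c'\subseteq F_c\cup Y$ for both $c<2$. The condition $(F_0,F_1,Y)$ \textbf{decides $b$ on side $c$} if
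\[
J(F_c\cup E)\cap[0,b)=J(F_c)\cap[0,b)\quad\text{for every finite }E\subseteq Y.
\]
\end{defn}

Extending and deciding are $\Pi_1(W)$ relations on codes, so they belong to $\NN$. Extension is transitive. If $p$ decides $b$ on side $c$, then every extension of $p$ decides every $b'\le b$ on side $c$. Moreover, if $(F_0,F_1,Y)$ decides $e+1$ on side $c$, then
\begin{equation}
\label{eq:force}
\Phi_e^{Z\oplus(F_c\cup E)}\text{ halts for some finite }E\subseteq Y
\quad\Longrightarrow\quad e\in J(F_c).
\end{equation}
To see this, add to $E$ an element of $Y$ larger than the running time.

\begin{lem}
\label{lem:generic}
Let $\PP$ be a nonempty family of conditions whose set of codes is $\Sigma^0_1$ definable in $(M,\NN)$. Suppose that for every $p\in\PP$ and every $b$, some extension of $p$ in $\PP$ decides $b$ on at least one side. Then there are $c<2$ and an unbounded set $G$ such that $Z\oplus G$ preserves $\BS_2$ and the following holds.
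\begin{itemize}
\item[$(*)$] For every $b$, some $(F_0,F_1,Y)\in\PP$ decides $b$ on side $c$ and satisfies $G\cap[0,b]\subseteq F_c\subseteq G\subseteq F_c\cup Y$.
\end{itemize}
\end{lem}

\begin{proof}
Since $\NN$ may not allow primitive recursion, we index our conditions by an unbounded set rather than by all of $M$.

Fix $Q\in\NN$ such that $p$ codes a member of $\PP$ exactly when $\langle p,w\rangle\in Q$ for some $w$. Call $u=\langle p,w,z\rangle$ a \emph{state} if $\langle p,w\rangle\in Q$, and write $p_u=(F_0^u,F_1^u,Y^u)$ for its condition. The coordinate $z$ ensures that each member of $\PP$ occurs in arbitrarily large states. For a state $u$, let $u^+$ be the least state $v>u$ such that $p_v$ extends $p_u$ and decides $u$ on some side. It exists by hypothesis and the least number principle for sets in $\NN$. The relation $v=u^+$ belongs to $\NN$.

Fix a state $u_0$. A \emph{run} is a finite set of states with least element $u_0$ in which each element $u$ other than the greatest is immediately followed by $u^+$. Of any two runs, one is an initial segment of the other. Let $O$ be the union of all runs. We can test whether $v\in O$ by examining the finite subsets of $[0,v]$, so $O\in\NN$. Every run can be lengthened, so $O$ has no greatest element. A nonempty bounded set in $\NN$ does have a greatest element, and hence $O$ is unbounded. By bounded induction along a run, $p_v$ extends $p_u$ whenever $u\le v$ are in $O$.

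Because $O$ is unbounded, each $b$ is decided on some side by some $p_u$ with $u\in O$. There is a single side $c$ which works for every $b$: if $b_0$ were never decided on side 0 and $b_1$ never on side 1, their maximum would never be decided. Let
\[
G=\bigcup_{u\in O}F_c^u.
\]
For each $u\in O$ we have $F_c^u\subseteq G\subseteq F_c^u\cup Y^u$, so $F_c^u$ is an initial segment of $G$. Given $n$, let $e$ be a program which searches the second half of its oracle for an element greater than $n$. If $p_u$ decides $e+1$ on side $c$, then $F_c^u$ has such an element by (\ref{eq:force}). Therefore $G$ is unbounded, and $p_u$ witnesses $(*)$ for all sufficiently large $u\in O$.

It remains to check $\BS_2$. The set $J^*=\bigcup_{u\in O}J(F_c^u)$ is $\Sigma^0_1$ definable in $(M,\NN)$. So is its complement, since
\[
e\notin J^*\iff\exists u\in O\ \bigl(p_u\text{ decides }e+1\text{ on side }c\text{ and }e\notin J(F_c^u)\bigr).
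\]
Thus $J^*\in\NN$. Consider a formula $\exists v\,\theta(x,v)$, where $\theta$ is bounded and may mention $Z\oplus G$. Let $r(x)$ be the program which searches for a witness $v$, so that $r\in\NN$. The truth of $\theta(x,v)$ depends only on a bounded initial segment of $Z\oplus G$, and all such segments are finite. As the sets $F_c^u$ are arbitrarily long initial segments of $G$, the formula holds exactly when $r(x)\in J^*$.

It follows that every $\Sigma_1(Z\oplus G)$ or $\Pi_1(Z\oplus G)$ relation belongs to $\NN$. Bounded induction in $\NN$ now gives $\IS_1(Z\oplus G)$. Likewise, $\BS^0_1$ in $\NN$ gives bounding for $\Pi_1(Z\oplus G)$ formulas, and hence $\BS_2(Z\oplus G)$.
\end{proof}

\section{Pairs of numbers}
\label{sec:rt}

Recall that an instance of $\RT^2_2$ assigns a color $f(u,v)<2$ to each pair $u<v$. We show that any instance can be solved without losing $\BS_2$.

\begin{thm}
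\label{thm:rt}
Suppose that $Z$ preserves $\BS_2$ and that $f:[M]^2\to2$ is in $M[Z]$. There is a set $G$ such that $Z\oplus G$ preserves $\BS_2$ and $M[Z\oplus G]$ contains an unbounded homogeneous set for $f$.
\end{thm}

Take $\W$, $\NN$ and $\U$ as in Section \ref{sec:frame}. Let $\PP$ consist of the conditions $(F_0,F_1,Y)$ such that $Y\in\U$ and, for each $c<2$, $f$ has constant value $c$ on $F_c\times Y$. It contains $(\emptyset,\emptyset,M)$, and its set of codes is in $\NN$.

We first explain the difficulty in deciding $b$. The natural approach is to make one more of the first $b$ programs halt, consult $\U$ to see which elements remain available, and repeat. This is a recursion of length about $b$ in $\NN$, and it need not be possible to finish it.

Instead, we suppose that $b$ cannot be decided and derive a contradiction within $\W$. We lay out $N$ consecutive intervals, each of which allows progress even after it has been split into many pieces. We thin these intervals from last to first, until the color of a pair taken from two different intervals depends only on the intervals. The finite Ramsey theorem then lets us make progress more often than is possible. We cannot control which color it gives us, so we count progress on both sides at once, regardless of color.

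\begin{lem}
\label{lem:rt}
For every $(F_0,F_1,Y)\in\PP$ and every $b$, there is an extension in $\PP$ which decides $b$ on some side.
\end{lem}

\begin{proof}
For finite $F\subseteq Y$, let
\[
\mu(F)=|J(F_0\cup F)\cap[0,b)|+|J(F_1\cup F)\cap[0,b)|.
\]
Then $\mu(F)\le2b$, and neither summand decreases when elements are added above $F$. Call a finite set $A\subseteq Y\setminus[0,x]$ \emph{$x$-small} if there are a finite $F\subseteq Y\cap[0,x]$ and $c<2$ such that
\begin{enumerate}
\item[(i)] $f(u,v)=c$ for all $u\in F$ and $v\in A$, and
\item[(ii)] $\mu(F\cup E)=\mu(F)$ for every finite $E\subseteq A$.
\end{enumerate}
This relation belongs to $\W$. The empty set is $x$-small, and a witness $(F,c)$ for $A$ also works for each subset of $A$. Apply Lemma \ref{lem:blocks} with $X=Y$.

Suppose that (a) holds for $x$ and $X'$. There are finitely many candidates $(F,c)$. If each failed for some initial segment of $X'$, then by $\BS^0_1$ in $\W$ they would all fail for one initial segment, contrary to (a). So one pair $(F,c)$ works for every finite subset of $X'$. Replace $F_c$ by $F_c\cup F$, keep $F_{1-c}$, and replace $Y$ by $X'$. The result is an extension in $\PP$ by (i), and it decides $b$ on side $c$ by (ii).

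We finish by showing that (b) is impossible. The argument takes place in $(M,\W)$ and involves only finite objects. By the finite Ramsey theorem, fix $N$ such that every $2$-coloring of the pairs from an $N$-element set has a homogeneous set of size $2b+1$. Take $x_0<\dots<x_N$ and the sets $X_i$ from (b), with $x_0=0$ and $k(x)=2^{x+1+N}$.

For $i=N-1,\dots,0$, in this order, we choose a set $A_i\subseteq X_i$ which is not $x_i$-small. Such a set is nonempty, and we let $a_i=\min A_i$. Given $a_j$ for $i<j<N$, color each $v\in X_i$ by the two sequences
\[
\langle f(u,v)\mid u\le x_i\rangle\quad\text{and}\quad\langle f(v,a_j)\mid i<j<N\rangle.
\]
There are at most $k(x_i)$ colors, so we can let $A_i$ be the first class which is not $x_i$-small. If $i<j$, $u\in A_i$ and $v\in A_j$, then
\[
f(u,v)=f(u,a_j)=f(a_i,a_j).
\]
The first equality holds because $v$ and $a_j$ have the same first sequence. The second holds because $u$ and $a_i$ have the same second sequence.

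Choose $i_0<\dots<i_{2b}$ such that $\{a_{i_0},\dots,a_{i_{2b}}\}$ is homogeneous, with color $c$. Starting from $F^0=\emptyset$, we define finite sets $F^r\subseteq\bigcup_{q<r}A_{i_q}$ for $r\le 2b+1$. Given $F^r$ with $r\le 2b$, we have $F^r\subseteq Y\cap[0,x_{i_r}]$, and $(F^r,c)$ satisfies (i) for $A_{i_r}$. Since $A_{i_r}$ is not $x_{i_r}$-small, (ii) fails. So there is $E\subseteq A_{i_r}$ with $\mu(F^r\cup E)>\mu(F^r)$. Let $F^{r+1}=F^r\cup E$ for the first such $E$. Then $\mu(F^{2b+1})\ge2b+1$, a contradiction.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:rt}]
By Lemma \ref{lem:rt}, we can apply Lemma \ref{lem:generic} to obtain $c$ and $G$. By $(*)$ and the definition of $\PP$, for each $b$ all sufficiently large $v\in G$ satisfy $f(u,v)=c$ for every $u\in G\cap[0,b]$. Let $v_0=\min G$, and let $v_{n+1}$ be the least $v\in G$ above $v_n$ such that $f(u,v)=c$ for every $u\in G\cap[0,v_n]$. This recursion can be carried out in $M[Z\oplus G]$, and $\{v_n\mid n\in M\}$ is unbounded and homogeneous.
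\end{proof}

\section{Single nodes}
\label{sec:tt1}

Recall that an instance of $\TT^1$ may use any finite number of colors, including a nonstandard number. In this section we prove the analogue of Theorem \ref{thm:rt} for such instances and then deduce the conservation theorem.

\begin{thm}
\label{thm:tt}
Suppose that $Z$ preserves $\BS_2$, that $l\in M$ and that $g:2^{<M}\to l$ is in $M[Z]$. There is a set $G$ such that $Z\oplus G$ preserves $\BS_2$ and $M[Z\oplus G]$ contains a homogeneous self-embedding for $g$.
\end{thm}

We cannot keep one side for each color, because the choice of $c$ in Lemma \ref{lem:generic} needs the number of sides to be standard. Instead, we fix at the outset a color which occupies a positive proportion of many levels. Classically, such a color class contains a copy of the binary tree (see Bicker and Voigt \cite{bv}). We keep a positive proportion of nodes available above each node that we choose, and a counting argument takes the place of the finite Ramsey theorem.

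Take $\W$, $\NN$ and $\U$ as before. Identify strings with numbers so that shorter strings come first. For a set $Y$ of strings and $n\ge|\sigma|$, let $d_n(Y\mid\sigma)$ be the proportion of the extensions of $\sigma$ of length $n$ which lie in $Y$. For $n<|\sigma|$, let it be $0$. We say that $Y$ is \textbf{$\delta$-dense above $F$ on $X$} if
\[
d_n(Y\mid\sigma)\ge\delta\quad\text{for all }n\in X\text{ and }\sigma\in F\cup\{\lambda\}.
\]
Here $\delta$ is a positive rational in the sense of $M$.

Color each $n$ by the least $j<l$ for which $d_n(g^{-1}(j)\mid\lambda)\ge1/l$. By Lemma \ref{lem:U}, there is a color class $D$ of $g$ which is $1/l$-dense above $\emptyset$ on a member of $\U$. In this section both sides of a condition are equal, and we write $(F,Y)$ for $(F,F,Y)$. Let $\PP$ consist of the conditions $(F,Y)$ such that $F\cup Y\subseteq D$ and $Y$ is $\delta$-dense above $F$ on $X$, for some $\delta>0$ and $X\in\U$. It contains $(\emptyset,D)$. Given $\delta$ and an index for $X$, the density requirement is $\Pi_1(W)$, so the set of codes for $\PP$ is $\Sigma^0_1$ definable in $(M,\NN)$.

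\begin{lem}
\label{lem:tt}
For every $(F,Y)\in\PP$ and every $b$, there is an extension in $\PP$ which decides $b$.
\end{lem}

\begin{proof}
Let $\delta$ and $X$ witness that $(F,Y)\in\PP$, and let $m=|F\cup\{\lambda\}|$. Choose $N$ with $N\delta^m\ge b+1$. In particular, $N\ge b+1$. Put
\[
\eps=\frac1{N^22^N}\qquad\text{and}\qquad\mu(F')=|J(F')\cap[0,b)|.
\]
Call a finite set $A\subseteq X\setminus[0,x]$ \emph{$x$-small} if there are finite sets $F'$ and $Y'$ such that
\begin{enumerate}
\item[(i)] $F\subseteq F'\subseteq F\cup\{\tau\in Y\mid|\tau|\le x\}$ and $Y'\subseteq\{\tau\in Y\mid|\tau|\in A\}$,
\item[(ii)] $Y'$ is $\eps2^{-x}$-dense above $F'$ on $A$, and
\item[(iii)] $\mu(F'\cup E)=\mu(F')$ for every finite $E\subseteq Y'$.
\end{enumerate}
Note that (i) implies $F'<Y'$. This relation is in $\W$, and the empty set is $x$-small. A witness for $A$ gives a witness for any subset of $A$ by discarding levels of $Y'$. So Lemma \ref{lem:blocks} applies.

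Suppose that (a) holds for $x$ and $X'$. The witnesses for the sets $X'\cap[0,n]$ form a tree under restriction, whose levels are nonempty and are computed in $\W$ as finite sets. Weak K\"onig's Lemma in $\W$ gives a finite $F'$ and a set $Y'\in\W$ which satisfy (i)--(iii) with $X'$ in place of $A$. Then $(F',Y')$ is the required extension.

As before, we show that (b) is impossible by a finite argument in $(M,\W)$. Take $x_0<\dots<x_N$ and the sets $X_i$ from (b), where $x_0$ is at least the length of every node in $F$ and $k(x)=2^{2^{N+x+1}}$.

\medskip
\noindent\emph{Step 1: thinning the levels.}
For $i=N-1,\dots,0$, we first define a set of nodes $Y_S$ for each finite $S\subseteq[0,N)$ with $\min S=i$. We then define $A_i\subseteq X_i$ and $a_i=\min A_i$. Let
\[
Y_{\{i\}}=\{\tau\in Y\mid|\tau|\in X_i\}.
\]
If $S=\{i\}\cup S'$ and $j=\min S'>i$, let
\[
Y_S=\{\tau\in Y_{\{i\}}\mid d_{a_j}(Y_{S'}\mid\tau)\ge\eps\}.
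\]
Color each $n\in X_i$ by the set of pairs $(S,\sigma)$ such that $\min S=i$, $|\sigma|\le x_i$ and $d_n(Y_S\mid\sigma)\ge\eps$. There are at most $k(x_i)$ colors. Let $A_i$ be the first class which is not $x_i$-small. For $\min S=i$ and $|\sigma|\le x_i$, this choice ensures that
\begin{equation}
\label{eq:levels}
d_{a_i}(Y_S\mid\sigma)\ge\eps\quad\Longrightarrow\quad d_n(Y_S\mid\sigma)\ge\eps\text{ for all }n\in A_i.
\end{equation}

\noindent\emph{Step 2: estimating the size of $Y_S$.}
Let $B_S$ be the set of strings $\pi$ of length $x_N$ such that $\pi\restriction a_i\in Y$ for every $i\in S$. We claim that if $i=\min S$ and $|\sigma|\le x_i$, then
\begin{equation}
\label{eq:estimate}
d_{x_N}(B_S\mid\sigma)\le d_{a_i}(Y_S\mid\sigma)+(|S|-1)\eps.
\end{equation}
We use induction on $|S|$. When $|S|=1$, the two sides are equal. Otherwise, write $S=\{i\}\cup S'$ with $j=\min S'>i$. The left side is the average of $d_{x_N}(B_S\mid\tau)$ over the extensions $\tau$ of $\sigma$ of length $a_i$. This quantity is at most $1$ for $\tau\in Y_S$, and it is $0$ for $\tau\notin Y$. For $\tau\in Y\setminus Y_S$, the induction hypothesis gives
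\[
d_{x_N}(B_S\mid\tau)=d_{x_N}(B_{S'}\mid\tau)\le d_{a_j}(Y_{S'}\mid\tau)+(|S|-2)\eps<(|S|-1)\eps.
\]
Averaging proves (\ref{eq:estimate}).

\medskip
\noindent\emph{Step 3: choosing $b+1$ intervals.}
For each $\sigma\in F\cup\{\lambda\}$, choose an extension $\pi_\sigma$ of length $x_N$, uniformly and independently. (The probabilities below are ratios of sizes of finite sets.) Let $R$ be the set of $i<N$ such that $\pi_\sigma\restriction a_i\in Y$ for all these $\sigma$. Since $a_i\in X$, each $i$ is in $R$ with probability at least $\delta^m$. So the expected value of $|R|$ is at least $b+1$. It is also at most $b+N\Pr(|R|>b)$, and therefore $\Pr(|R|>b)\ge1/N$.

It follows that some set $S=\{i_0<\dots<i_b\}$ is contained in $R$ with probability at least $1/(N2^N)=N\eps$. For every $\sigma\in F\cup\{\lambda\}$ we then have $d_{x_N}(B_S\mid\sigma)\ge N\eps$, and (\ref{eq:estimate}) gives
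\begin{equation}
\label{eq:start}
d_{a_{i_0}}(Y_S\mid\sigma)\ge(N-b)\eps\ge\eps.
\end{equation}

\noindent\emph{Step 4: the contradiction.}
Let $V_{-1}=F\cup\{\lambda\}$, and for $0\le r\le b$ let
\[
V_r=\{\tau\in Y_{\{i_r,\dots,i_b\}}\mid|\tau|\in A_{i_r}\}.
\]
For $\tau\in V_{r-1}$ and $n\in A_{i_r}$, we have $d_n(V_r\mid\tau)\ge\eps$. For $r=0$, this follows from (\ref{eq:start}) and (\ref{eq:levels}). For $r>0$, it follows from the definition of $Y_{\{i_{r-1},\dots,i_b\}}$ and (\ref{eq:levels}). In particular, each node of $V_{r-1}$ has an extension in $V_r$. Hence each $\sigma\in V_{-1}\cup\dots\cup V_{r-1}$ is an initial segment of some $\tau\in V_{r-1}$. Since $|\tau|\le x_{i_r}$, we obtain
\begin{equation}
\label{eq:dense}
d_n(V_r\mid\sigma)\ge\eps2^{-x_{i_r}}\quad\text{for all }n\in A_{i_r}.
\end{equation}

Start with $F^0=F$. Suppose that $r\le b$ and $F\subseteq F^r\subseteq F\cup\bigcup_{0\le q<r}V_q$. The pair $(F^r,V_r)$ satisfies (i) for $A=A_{i_r}$ and $x=x_{i_r}$, and it satisfies (ii) by (\ref{eq:dense}). As $A_{i_r}$ is not $x_{i_r}$-small, (iii) fails. Let $F^{r+1}=F^r\cup E$ for the first $E\subseteq V_r$ with $\mu(F^r\cup E)>\mu(F^r)$. Then $\mu(F^{b+1})>b$, which is impossible.
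\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:tt}]
Lemmas \ref{lem:tt} and \ref{lem:generic} give an unbounded $G\subseteq D$ such that $Z\oplus G$ preserves $\BS_2$. We claim that every $\sigma\in G$ has two incomparable extensions in $G$. Let $e$ be a program which searches the second half of its oracle for two such nodes. By $(*)$, there is $(F,Y)\in\PP$ which decides $e+1$ and satisfies $\sigma\in F\subseteq G$. For some $\delta>0$, we have $d_n(Y\mid\sigma)\ge\delta$ for unboundedly many $n$, so $Y$ contains two distinct extensions of $\sigma$ of the same length. By (\ref{eq:force}), $e\in J(F)$, which proves the claim.

In $M[Z\oplus G]$, let $h(\lambda)=\min G$, and let $h(\rho0)$ and $h(\rho1)$ be the first pair of incomparable extensions of $h(\rho)$ in $G$. This recursion defines a self-embedding with range contained in $D$.
\end{proof}

We can now combine the two constructions.

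\begin{thm}
\label{thm:main}
If $M$ is countable and $Z\subseteq M$ preserves $\BS_2$, then there is a family $\mathcal S$ containing $Z$ such that $(M,\mathcal S)\models\WKL_0+\RT^2_2+\TT^1$. Consequently, $\WKL_0+\RT^2_2+\TT^1$ is $\Pi^1_1$ conservative over $\RCA_0+\BS^0_2$.
\end{thm}

\begin{proof}
We define sets $Z_n$ which preserve $\BS_2$, for standard $n$, starting with $Z_0=Z$. At step $n$, we take one instance of Weak K\"onig's Lemma, $\RT^2_2$ or $\TT^1$ in $M[Z_n]$. By Theorem \ref{thm:known}(1), \ref{thm:rt} or \ref{thm:tt}, respectively, there is $Z_{n+1}=Z_n\oplus G$ which preserves $\BS_2$ such that $M[Z_{n+1}]$ contains a solution. Each $M[Z_n]$ is countable, so we can arrange that every instance which appears is eventually treated. Let $\mathcal S$ consist of all the sets in the models $M[Z_n]$. Any finitely many of them lie in one $M[Z_n]$, so $(M,\mathcal S)\models\RCA_0$. The three principles hold by construction.

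Now suppose that $\varphi$ is arithmetical and that $\RCA_0+\BS^0_2$ does not prove $\forall X\varphi(X)$. There are a countable $M$ and a set $Z$ preserving $\BS_2$ for which $\varphi(Z)$ is false. It remains false in $(M,\mathcal S)$.
\end{proof}

\begin{cor}
\label{cor:fo}
The first order part of each of the theories $\RCA_0+\RT^2_2$, $\RCA_0+\TT^1$ and $\WKL_0+\RT^2_2+\TT^1$ is axiomatized by $\BS_2$.
\end{cor}

\begin{proof}
Each of them proves $\BS_2$ \cite{hirst,chm}. Conversely, Theorem \ref{thm:main} with $Z=\emptyset$ expands every countable model of $\BS_2$ to a model of all three.
\end{proof}

\section{Pairs of nodes}
\label{sec:tt2}

Since $\TT^2_2$ is the natural common strengthening of $\RT^2_2$ and $\TT^1$, one might expect Theorem \ref{thm:main} to extend to it. We show that it does not, using a form of the \textbf{cardinality scheme} (compare \cite{sesl}). Let $\CS^0_3$ be the scheme stating that no $\Sigma^0_3$ definable partial function maps a bounded set onto $\N$. That is, for each $\Sigma^0_3$ formula $\varphi(y,x)$, there is no $a$ such that each $y<a$ satisfies $\varphi(y,x)$ for at most one $x$, while each $x$ satisfies $\varphi(y,x)$ for some $y<a$.

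\begin{thm}
\label{thm:card}
$\RCA_0+\TT^2_2$ proves $\CS^0_3$.
\end{thm}

The idea is that a failure of $\CS^0_3$ lets us attend to every finite antichain from some stage on, while attending to at most $a$ antichains at a time. We use this to force a homogeneous self-embedding to grow quickly. As in the coding arguments of \cite{bklss}, an iteration then bounds the settling time of a $\Sigma^0_1$ set. We need the following elementary fact, a version of which is used in \cite{cgm}.

\begin{lem}[$\RCA_0$]
\label{lem:reps}
If $A_0,\dots,A_{k-1}$ are finite antichains in $2^{<\N}$, each of size at least $k$, then there are pairwise incomparable nodes $\rho_i\in A_i$ for $i<k$.
\end{lem}

\begin{proof}
Take a longest node in the union. If it lies in $A_i$, call it $\rho_i$ and discard $A_i$. Any remaining node comparable with $\rho_i$ is an initial segment of it, so each other antichain has at most one such node. Delete these nodes and repeat with the remaining $k-1$ antichains.
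\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:card}]
We reason in $\RCA_0+\TT^2_2$, which proves $\RT^2_2$ and hence $\BS^0_2$. Suppose that $\varphi$ and $a$ violate $\CS^0_3$. Write
\[
\varphi(y,x)\iff\exists u\,\forall v\ \langle y,x,u,v\rangle\in K,
\]
where $K$ is a $\Sigma^0_1$ definable class with an enumeration $K_0\subseteq K_1\subseteq\cdots$. We do not yet know that $K$ is a set. Let $K[t]$ be the string of length $t$ giving its characteristic function below $t$, and define $K_s[t]$ similarly. By $\Sigma^0_1$ induction, $K[t]$ exists and equals $K_s[t]$ for all large $s$.

Say that a binary string $\alpha$ \emph{refutes} $(y,x,u)$ if $\alpha(\langle y,x,u,v\rangle)$ is defined and equal to $0$ for some $v$. For each $y<a$, take the least pair $\langle x,u\rangle<|\alpha|$, if there is one, such that $\alpha$ does not refute $(y,x,u)$. Let $R(\alpha)$ be the set of first coordinates of these pairs. Then $|R(\alpha)|\le a$. We claim that
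\begin{equation}
\label{eq:eventually}
\forall x\,\exists t_0\,\forall t\ge t_0\ \ x\in R(K[t]).
\end{equation}
Given $x$, choose $y<a$ and a witness $u$ for $\varphi(y,x)$. No $K[t]$ refutes $(y,x,u)$. For each $\langle x',u'\rangle<\langle x,u\rangle$ with $x'\ne x$, the formula $\varphi(y,x')$ is false, so $\langle y,x',u',v\rangle\notin K$ for some $v$. By $\BS^0_2$, these witnesses $v$ can be bounded. For large $t$, the string $K[t]$ therefore refutes all these triples $(y,x',u')$, and the pair selected for $y$ has first coordinate $x$. This proves (\ref{eq:eventually}).

From a string $\alpha$ we compute a coloring $\chi_\alpha:2^{<\N}\to2$ as follows. List twice each antichain of size $2a$ whose code is in $R(\alpha)$. Lemma \ref{lem:reps} gives each such antichain $A$ two nodes $\rho_A^0,\rho_A^1\in A$, with all the chosen nodes pairwise incomparable. Let $\chi_\alpha(\sigma)=1$ exactly when $\sigma$ extends one of the nodes $\rho_A^1$. Then for both $c<2$, every extension of $\rho_A^c$ has color $c$.

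For $n<s$, let $\alpha(n,s)$ be the longest common initial segment of $K_n[n]$ and $K_s[n]$. For $\sigma\subsetneq\tau$, define
\[
f(\sigma,\tau)=\chi_{\alpha(|\sigma|,|\tau|)}(\sigma).
\]
Let $t(n)$ denote the greatest $t\le n$ such that $K_n[t]=K[t]$. This definable function is nondecreasing and unbounded, and $\alpha(n,s)=K[t(n)]$ for all large $s$.

Let $h$ be a homogeneous self-embedding for $f$, with color $c$. Its range $H$ is a set because $|h(\rho)|\ge|\rho|$. Each node of $H$ has arbitrarily long extensions in $H$, so
\begin{equation}
\label{eq:color}
\chi_{K[t(|\sigma|)]}(\sigma)=c\quad\text{for all }\sigma\in H.
\end{equation}
Fix an antichain $A\subseteq H$ of size $2a$. By (\ref{eq:eventually}), there is $n_0$ such that the code of $A$ is in $R(K[t(n)])$ for all $n\ge n_0$. By primitive recursion, let $n_{i+1}$ be the least $n>n_i$ such that every node of $A$ has an extension in $H$ with length in $[n_i,n]$.

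We claim that $t(n_{i+1})>t(n_i)$. If not, then $t(n)$ has a constant value $t$ on $[n_i,n_{i+1}]$. By (\ref{eq:color}), every node of $A$ has an extension of color $c$ under $\chi_{K[t]}$. This is false for the node $\rho_A^{1-c}$ chosen for $K[t]$.

The statement $t(n_i)\ge i$ is $\Pi^0_1$, so it holds for all $i$ by induction. Thus $j\in K$ if and only if $j\in K_{n_{j+1}}$, and $K$ is a set. We may now apply $\BS^0_2$ with parameter $K$ to (\ref{eq:eventually}). It gives a single $t$ such that $R(K[t])$ contains every $x\le a$, contradicting $|R(K[t])|\le a$.
\end{proof}

\begin{cor}
There is a sentence of first order arithmetic which is provable in $\RCA_0+\TT^2_2$ but is provable neither in $\RCA_0+\IS^0_2$ nor in $\WKL_0+\RT^2_2+\TT^1$.
\end{cor}

\begin{proof}
We use a standard model construction of Paris and Kirby (see \cite[Chapter 10]{kaye}). Let $M\models\mathrm{PA}+\neg\mathrm{Con}(\mathrm{PA})$, and let $M_0$ consist of the elements which are $\Sigma_3$ definable in $M$ without parameters. Then $M_0$ is a nonstandard $\Sigma_3$ elementary substructure of $M$, and $M_0\models\IS_2$.

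Let $\varphi(y,x)$ say that $x$ is the first coordinate of the least pair which satisfies the $\Pi_2$ formula with code $y$. Over $\BS_2$, this is equivalent to a $\Sigma_3$ formula, and it defines a partial function. Suppose that $x\in M_0$ is defined in $M$ by $\exists u\,\psi(x,u)$, where $\psi$ is $\Pi_2$. If $y$ is the standard code of $\psi$, then $\varphi(y,x)$ holds in $M$ and hence in $M_0$. So any nonstandard $a\in M_0$ violates the instance of $\CS^0_3$ given by $\varphi$.

This instance is a first order sentence, and it follows from $\RCA_0+\TT^2_2$ by Theorem \ref{thm:card}. It does not follow from $\RCA_0+\IS^0_2$, since $M_0$ with its $\Delta_1$ definable sets is a model of that theory. By Corollary \ref{cor:fo}, it does not follow from $\WKL_0+\RT^2_2+\TT^1$ either.
\end{proof}

\end{document}
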